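\documentclass[10pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\check H}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\title{On the Lin--Ni conjecture for the critical Neumann problem\\ in arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the smooth bounded domains $\Omega\subset\R^N$, $N\geq3$, in which the Lin--Ni conjecture holds for
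\[
-\Delta u+\mu u=u^{\frac{N+2}{N-2}},\quad u>0\ \text{ in }\Omega,\qquad \partial_\nu u=0\ \text{ on }\partial\Omega.
\]
The constant is the only solution for small $\mu>0$ if and only if $N=3$ and $\partial\Omega$ has nonnegative mean curvature. In every other domain there are infinitely many solutions for each $\mu>0$. No symmetry, nondegeneracy, or energy bound is assumed. The solutions are found with the dual method, by combining a local form of the dual nonlinear eigenvalue problem with a Borsuk--Ulam theorem for configuration spaces. On a closed manifold of dimension at least four, the same argument gives infinitely many positive solutions of any coercive Yamabe-type equation whose potential exceeds the geometric one at some point.
\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^N$, $N\geq3$, be a smooth bounded domain, let $p=\frac{N+2}{N-2}$, and let $\mu>0$. We are concerned with the critical Neumann problem
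\begin{equation}\label{P}
-\Delta u+\mu u=u^p,\quad u>0\ \text{ in }\Omega,\qquad \partial_\nu u=0\ \text{ on }\partial\Omega.
\end{equation}
Its solutions are the nontrivial critical points of
\[
I:H^1(\Omega)\to\R,\qquad I(u)=\frac12\int_\Omega(|\nabla u|^2+\mu u^2)-\frac1{p+1}\int_\Omega u_+^{p+1},
\]
and one of them is the constant $\mu^{1/(p-1)}$. For subcritical exponents, Lin, Ni, and Takagi \cite{LNT} showed that there is no other solution when $\mu$ is small. The \emph{Lin--Ni conjecture} \cite{LN} asserts that this remains true for \eqref{P}.

The answer is known to depend on the dimension and on the domain. Among radial functions in a ball, the conjecture holds if $N=3$ or $N\geq7$ and fails if $N=4,5,6$, see \cite{AY,BKP}. In dimensions $4,5,6$ it fails in every domain \cite{RW,WXY}, whereas it holds in convex domains of $\R^3$ \cite{Zh,WX}. Druet, Robert, and Wei \cite{DRW} proved it for $N=3$ and $N\geq7$ when the boundary has positive mean curvature, but only among solutions that satisfy a given energy bound.

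Our first result decides the conjecture in every smooth bounded domain. We write $H$ for the mean curvature of $\partial\Omega$, normalized so that $H=1$ for the unit ball.

\begin{theo}\label{th:main}
Let $\Omega\subset\R^N$, $N\geq3$, be a smooth bounded domain. The following are equivalent.
\begin{enumerate}
\item For all sufficiently small $\mu>0$, the constant is the only solution of \eqref{P}.
\item For some $\mu>0$, problem \eqref{P} has finitely many solutions.
\item $N=3$ and $H\geq0$ on $\partial\Omega$.
\end{enumerate}
\end{theo}

The main part of Theorem \ref{th:main} is a multiplicity result. Let $S$ be the best Sobolev constant of $\R^N$ and set $\beta_0:=\frac1{2N}S^{N/2}$.

\begin{theo}\label{th:mult}
Assume that $N\geq4$, or that $N=3$ and $H<0$ at some point of $\partial\Omega$. Then, for every $\mu>0$, there are solutions $u_n$ of \eqref{P} and integers $j_n\geq0$ such that
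\[
0<I(u_n)-j_n\beta_0\to0\qquad\text{and}\qquad \|u_n\|_{L^\infty(\Omega)}\to\infty\qquad\text{as }n\to\infty.
\]
\end{theo}

The closest earlier results are due to Wang, Wei, and Yan. They constructed infinitely many solutions for fixed $\mu$ in certain symmetric domains: nonconvex ones in \cite{WWY1}, and convex ones with $N\geq4$ in \cite{WWY2}. Their solutions consist of many bubbles placed along a circle, and the symmetry reduces the construction to a few parameters. In general domains, the constructions in \cite{RW,WXY} need $N\in\{4,5,6\}$ and $\mu$ small, and they yield finitely many solutions for each $\mu$. To our knowledge, the existence of infinitely many solutions in a general domain was open in every dimension, and for $N\geq7$ and small $\mu$ not even one nonconstant solution was known.

The next result shows that the hypothesis on $H$ in Theorem \ref{th:mult} is sharp.

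\begin{theo}\label{th:3d}
Assume that $N=3$ and $H\geq0$ on $\partial\Omega$. Then there is $\mu_0>0$ such that every solution of \eqref{P} with $\mu\in(0,\mu_0)$ is constant.
\end{theo}

This removes the convexity assumption of \cite{Zh,WX} and, in dimension three, the energy bound of \cite{DRW}. Positivity is essential: in the three-dimensional ball there are infinitely many sign-changing solutions for every $\mu>0$, see \cite{Wu}.

Our approach also applies on manifolds.

\begin{theo}\label{th:man}
Let $(M,g)$ be a closed connected Riemannian manifold of dimension $N\geq4$, with scalar curvature $S_g$, and let $h\in C^\infty(M)$ be such that $-\Delta_g+h$ is coercive. If $h>\frac{N-2}{4(N-1)}S_g$ at some point, then the set of positive solutions of
\[
-\Delta_gu+hu=u^p\quad\text{ in }M
\]
is infinite and unbounded in $L^\infty(M)$.
\end{theo}

If $h<\frac{N-2}{4(N-1)}S_g$ everywhere, then this set is compact \cite{Dr}. Above the threshold, infinitely many solutions were obtained on the round sphere under symmetry assumptions in \cite{CWY,VW}.

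\medskip

Let us describe the proof of Theorem \ref{th:mult}. It is based on the dual method, as used for the pure Neumann Lane--Emden equation by Salda\~na and Tavares \cite{ST}, who build on Comte and Knaap \cite{CK}. Let $K$ be the inverse of $-\Delta+\mu$ with Neumann boundary conditions, let $q:=\frac{p+1}p\in(1,2)$, and define
\begin{equation}\label{phi}
X:=\{f\in L^q(\Omega):f\geq0\},\qquad \phi(f):=\frac1q\int_\Omega f^q-\frac12\int_\Omega fKf.
\end{equation}
In \cite{ST}, compactness comes from comparing the nonlinear eigenvalue $\sup\int fKf/\|f\|_q^2$ with the value that this quotient takes on a concentrating bubble. We make the comparison locally, and we use it where it has the opposite sign. Under the assumptions of Theorem \ref{th:mult} there is a region in which concentrated functions have a quotient strictly \emph{below} the bubble value (Lemma \ref{l:local}). Hence $k$ bubbles in that region, each of energy $\beta\in\{\beta_0,2\beta_0\}$, are surrounded by a barrier whose height exceeds $k\beta$.

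The dual setting has a second advantage. Since $q<2$, the energy of a sum is bounded by the energies of its pairs, and this gives estimates that are uniform in $k$ (Proposition \ref{p:upper}). They show that the barrier can be crossed at a level $k\beta+o(1)$ as $k\to\infty$. In high dimensions this requires the bubbles to be packed closely, and a Borsuk--Ulam theorem allows us to put all of them on a line. We obtain Palais--Smale levels slightly above multiples of $\beta_0$, and bubbles alone cannot account for such levels.

Several ingredients come from other works. The interaction of many bubbles was first used in a topological argument by Bahri and Coron \cite{BC}, and their number serves as the large parameter in \cite{WY,WWY1,WWY2}. The Borsuk--Ulam theorem is the one in \cite{Gr,KHA,BLZ}; collinear configurations play a related role for hard spheres in \cite{BBK}. Theorem \ref{th:3d} rests on a Pohozaev sign argument of the kind found in \cite{LZ,Zh,DRW}, which we only need to apply to the highest peak.

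\medskip

Section \ref{s:pre} collects known facts and estimates for a single bubble. In Section \ref{s:mult} we develop the dual method and prove Theorem \ref{th:mult}. Section \ref{s:3d} deals with mean convex domains in $\R^3$ and contains the proofs of Theorems \ref{th:3d} and \ref{th:main}. Theorem \ref{th:man} is proved in Section \ref{s:man}.

\section{Preliminaries}\label{s:pre}

We write $\|\cdot\|_t$ for the norm of $L^t(\Omega)$, $\langle u,v\rangle:=\int_\Omega(\nabla u\cdot\nabla v+\mu uv)$, and $\|u\|^2:=\langle u,u\rangle$. The letters $c,C$ denote positive constants, which may depend on $\Omega$ and, except in Section \ref{s:3d}, on $\mu$. We pass to subsequences without relabeling.

Nontrivial critical points of $I$ are smooth and positive in $\overline\Omega$, by the Brezis--Kato argument (see \cite[Section 2]{ST}) and the maximum principle. The two-sided Gaussian bounds for the Neumann heat kernel \cite{GS} show that the kernel $G$ of $K$ satisfies
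\begin{equation}\label{G}
c|x-y|^{2-N}\leq G(x,y)\leq C|x-y|^{2-N},\qquad\text{and}\qquad G\geq c_\Omega/\mu\quad\text{if }\mu\leq1,
\end{equation}
where $c_\Omega>0$ depends only on $\Omega$.

By \cite{CGS}, the positive solutions of $-\Delta U=U^p$ in $\R^N$ are the bubbles
\[
U_{x,\eps}(y)=\Big(\frac{\sqrt{N(N-2)}\,\eps}{\eps^2+|y-x|^2}\Big)^{\frac{N-2}2},\qquad\text{and}\qquad \int_{\R^N}U_{x,\eps}^{p+1}=S^{N/2}.
\]
They are nondegenerate \cite{BE}: if $v$ is orthogonal in $D^{1,2}(\R^N)$ to $U=U_{x,\eps}$ and to its derivatives with respect to $x$ and $\eps$, then
\begin{equation}\label{nondeg}
p\int_{\R^N}U^{p-1}v^2\leq\frac N{N+4}\int_{\R^N}|\nabla v|^2.
\end{equation}

We use Struwe's global compactness theorem \cite{St} in its version for Neumann conditions, see \cite{GP,PT}. The negative part of a Palais--Smale sequence of $I$ tends to zero, so its profiles are nonnegative solutions in $\R^N$, or in a half-space with the Neumann condition. By reflection and \cite{CGS}, their energies are $2\beta_0$ and $\beta_0$, respectively. The theorem thus takes the following form.

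\begin{lemma}\label{l:PS}
If $I(u_n)\to\ell$ and $I'(u_n)\to0$, then $\ell=I(u)+j\beta_0$, where $j\geq0$ is an integer and $u$ is either zero or a solution of \eqref{P}.
\end{lemma}

We call such a number $\ell$ a \emph{Palais--Smale level}.

\begin{lemma}\label{l:bubble}
Let $U=U_{x,\eps}$ with $x\in\overline\Omega$ and $\eps\leq\frac12$. The following estimates hold uniformly in $x$.
\begin{itemize}
\item[i)] $\|U\|^2\leq\int_\Omega U^{p+1}+C\eps|\ln\eps|$ and $\|(U-KU^p)_+\|^2\leq C\eps|\ln\eps|$.
\item[ii)] If $x\in\partial\Omega$, then $\int_\Omega U^{p+1}=\frac12S^{N/2}+O(\eps)$.
\item[iii)] If $x\in\partial\Omega$ and $N=3$, then, for all $\zeta\in H^1(\Omega)\cap L^\infty(\Omega)$,
\[
\|U\|^2=\int_\Omega U^6-\sqrt3\,\pi H(x)\,\eps|\ln\eps|+O(\eps),\qquad \|I'(U)\|\leq C\sqrt\eps,\qquad |\langle U,\zeta\rangle|\leq C\sqrt\eps\,\|\zeta\|_\infty.
\]
\end{itemize}
\end{lemma}

\begin{proof}
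For $\varphi\in H^1(\Omega)$,
\begin{equation}\label{weakU}
\langle U,\varphi\rangle=\int_\Omega U^p\varphi+\mu\int_\Omega U\varphi+\int_{\partial\Omega}\varphi\,\partial_\nu U,\qquad
\partial_\nu U(y)=-(N-2)\frac{(y-x)\cdot\nu(y)}{\eps^2+|y-x|^2}\,U(y).
\end{equation}
The exterior ball condition gives $(y-x)\cdot\nu(y)\geq-C|y-x|^2$, and hence $\partial_\nu U\leq CU$. Moreover, $\int_\Omega U^2+\int_{\partial\Omega}U^2\leq C\eps|\ln\eps|$. We obtain i) by taking $\varphi=U$ and $\varphi=(U-KU^p)_+$.

Let $x\in\partial\Omega$, and let $y'$ be the tangential component of $y-x$. Near $x$, the domain differs from its tangent half-space by a set of thickness $O(|y'|^2)$, which gives ii). If $A_x$ denotes the second fundamental form, then
\begin{equation}\label{II}
(y-x)\cdot\nu(y)=\tfrac12A_x(y',y')+O(|y-x|^3)\qquad\text{for }y\in\partial\Omega.
\end{equation}
In particular, $|\partial_\nu U|\leq CU$. For $N=3$, integration in polar coordinates yields $\int_{\partial\Omega}U\partial_\nu U=-\sqrt3\,\pi H(x)\eps|\ln\eps|+O(\eps)$, while $\|U\|_2$, $\|U\|_{L^{4/3}(\partial\Omega)}$, and $\int_\Omega U^5$ are $O(\sqrt\eps)$. Now iii) follows from \eqref{weakU} and the trace embedding into $L^4(\partial\Omega)$.
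\end{proof}

\section{Existence of infinitely many solutions}\label{s:mult}

In this section $\mu>0$ is fixed. We treat the two cases of Theorem \ref{th:mult} together, with the following notation.
\begin{itemize}
\item[(A)] If $N\geq4$, then $\Sigma:=\Omega$, $m:=S^{N/2}$, and $\cB$ is an open ball with $\overline\cB\subset\Omega$.
\item[(B)] If $N=3$, then $\Sigma:=\partial\Omega$, $m:=\frac12S^{3/2}$, and $\cB\subset\partial\Omega$ is an open disc with $H<0$ on $\overline\cB$.
\end{itemize}
We set $\beta:=m/N\in\{\beta_0,2\beta_0\}$ and $D:=m^{-2/N}$. Note that $Dm^{2/q}=m$.

\subsection{The dual method}

The first lemma transfers deformations from $I$ to the functional $\phi$ in \eqref{phi}.

\begin{lemma}\label{l:def}
If $[a,b]$ contains no Palais--Smale level, then there is a homotopy $\eta_s:\{\phi\leq b\}\to X$, $s\in[0,1]$, such that $\eta_0(f)=f$, $\phi(\eta_s(f))\leq\phi(f)$, and $\phi(\eta_1(f))\leq a$.
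\end{lemma}

\begin{proof}
The function $J(f,u):=\frac1q\int_\Omega f^q-\int_\Omega fu+\frac12\|u\|^2$ is convex in each of the variables $f\in X$ and $u\in H^1(\Omega)$, and
\[
\phi(f)=\min_uJ(f,u)=J(f,Kf),\qquad I(u)=\min_fJ(f,u)=J(u_+^p,u).
\]
Hence $I(Kf)\leq\phi(f)$ and $\phi(u_+^p)\leq I(u)$. Moreover, $\phi\leq J(\cdot,Kf)\leq\phi(f)$ on the segment from $f$ to $(Kf)^p$. The standard deformation lemma gives a deformation $\tilde\eta_s$ of $\{I\leq b\}$ into $\{I\leq a\}$ along which $I$ does not increase. We follow first the segment and then the path $(\tilde\eta_s(Kf))_+^p$.
\end{proof}

\begin{lemma}\label{l:conc}
Let $f_n\in X$ satisfy $\|f_n\|_q^q\to m$, $\|f_n\|_1\to0$, and $\liminf\int_\Omega f_nKf_n\geq m$. In case (A), assume also that the supports lie in a fixed compact subset of $\Omega$. Let $u_n:=Kf_n$. Then, up to a subsequence, the measures $f_n^q$, $u_n^{p+1}$, and $|\nabla u_n|^2$ converge weakly to $m\delta_z$ for some $z\in\Sigma$.
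\end{lemma}

\begin{proof}
We have $u_n\rightharpoonup0$ in $H^1(\Omega)$ and $\|u_n\|^2=\int_\Omega f_nu_n\to\ell\geq m$. By Lions' concentration-compactness lemma \cite{Li} and Cherrier's inequality \cite{Ch},
\[
u_n^{p+1}\rightharpoonup\sum_za_z\delta_z,\qquad a_z\leq(D_zb_z)^{\frac{p+1}2},\qquad\sum_zb_z\leq\ell.
\]
Here $b_z$ is the mass at $z$ of the limit of $|\nabla u_n|^2$, $D_z=1/S$ in $\Omega$, and $D_z=2^{2/N}/S$ on $\partial\Omega$. In case (A), $u_n\to0$ uniformly near $\partial\Omega$ by \eqref{G}. In both cases, therefore, $D_z\leq D$ whenever $a_z>0$. By H\"older's inequality,
\[
\ell\leq m^{\frac1q}\Big(\sum_za_z\Big)^{\frac1{p+1}}\leq m^{\frac1q}(D\ell)^{\frac12}=(m\ell)^{\frac12}\leq\ell.
\]
Thus $\ell=m$ and there is a single atom $z$, with $a_z=b_z=m$ and $D_z=D$. In particular, $z\in\Sigma$. For every ball $B$ centered at $z$ we have $\int_{B\cap\Omega}f_nu_n\to m$, so H\"older's inequality gives $\liminf\int_{B\cap\Omega}f_n^q\geq m$.
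\end{proof}

The hypotheses of Theorem \ref{th:mult} enter through the next inequality.

\begin{lemma}\label{l:local}
For every $L>0$ there is $\sigma>0$ such that, if $y\in\overline\cB$ and $f\in X$ vanishes outside $B_\sigma(y)$, then
\begin{equation}\label{local}
\int_\Omega fKf\leq D\|f\|_q^2-L\|f\|_1^2.
\end{equation}
\end{lemma}

\begin{proof}
\textbf{Case (A):} Let $\Gamma_\mu$ be the fundamental solution of $-\Delta+\mu$ in $\R^N$. The function $G(x,y)-\Gamma_\mu(x-y)$ is bounded on compact subsets of $\Omega\times\Omega$. Since $N\geq4$,
\[
\Gamma_0(x)-\Gamma_\mu(x)=\int_0^\infty(1-e^{-\mu t})(4\pi t)^{-\frac N2}e^{-\frac{|x|^2}{4t}}\,dt\to\infty\qquad\text{as }x\to0.
\]
For small $\sigma$ we thus have $G(x,x')\leq\Gamma_0(x-x')-L$ for $x,x'\in B_\sigma(y)$. The claim follows from the dual Sobolev inequality $\int f\,(\Gamma_0*f)\leq S^{-1}\|f\|_q^2$.

\smallskip

\textbf{Case (B):} If the claim fails, then there are $f_n\in X$, whose supports shrink to a point $z\in\overline\cB$, such that $\|f_n\|_q^q=m$ and $u_n:=Kf_n$ satisfies
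\begin{equation}\label{contra}
\|u_n\|^2>m-L\|f_n\|_1^2.
\end{equation}
Since $\|f_n\|_1\to0$, Lemma \ref{l:conc} applies. If we cut off $u_n$ near $z$, flatten the boundary, and reflect, we get an even minimizing sequence for $S$. By \cite{Li}, $u_n$ is then at distance $o(1)$ from a bubble centered on $\partial\Omega$. Choosing the closest multiple of such a bubble, as in \cite{APY}, we write
\[
u_n=\alpha(U+v),\qquad U=U_{x,\eps},\quad x\in\partial\Omega,\quad x\to z,\quad\eps\to0,\quad\alpha\to1,\quad\|v\|\to0,
\]
where $v$ is orthogonal to $U$, to $\partial_\eps U$, and to the tangential derivatives of $U$ with respect to $x$. Let $\omega_\eps:=\eps|\ln\eps|$. As $H(z)<0$, Lemma \ref{l:bubble} gives
\begin{equation}\label{three}
\|U\|^2-D^{-1}\|U\|_{p+1}^2\geq c\,\omega_\eps,\qquad\|I'(U)\|^2=o(\omega_\eps),\qquad\sup_{0\leq\zeta\leq1}\langle U,\zeta\rangle^2=o(\omega_\eps).
\end{equation}
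After rescaling and even reflection, any weak limit of $v/\|v\|$ satisfies the orthogonality conditions for \eqref{nondeg}; the one involving the normal derivative holds by parity. Hence $p\int_\Omega U^{p-1}v^2\leq(\frac N{N+4}+o(1))\|v\|^2$. Also, $\int_\Omega U^pv=-I'(U)v$. By Taylor's formula and the concavity of $t\mapsto t^{2/(p+1)}$,
\[
\|U+v\|_{p+1}^2\leq\|U\|_{p+1}^2+(D+o(1))\Big(2\int_\Omega U^pv+p\int_\Omega U^{p-1}v^2\Big)+o(\|v\|^2).
\]
Together with \eqref{three}, this yields
\[
R_n:=\|u_n\|^2-D^{-1}\|u_n\|_{p+1}^2\geq c\,(\omega_\eps+\|v\|^2).
\]
Choose $0\leq\zeta_n\leq1$, equal to $1$ on the support of $f_n$, with $\|\zeta_n\|\to0$. By \eqref{three},
\[
\|f_n\|_1^2=\langle u_n,\zeta_n\rangle^2=o(\omega_\eps+\|v\|^2)=o(R_n).
\]
Finally, $\|u_n\|^4\leq\|f_n\|_q^2\|u_n\|_{p+1}^2=m(\|u_n\|^2-R_n)$. Therefore $\|u_n\|^2\leq m-(1+o(1))R_n$, which contradicts \eqref{contra}.
\end{proof}

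\subsection{Sums of bubbles}

\begin{prop}\label{p:upper}
There are $\tau\in(0,\frac14)$ and $\eps_0,c,C>0$, independent of $k$, such that, for all $x_1,\dots,x_k\in\overline\Omega$, $t_1,\dots,t_k\in[1-\tau,1+\tau]$, and $\eps\leq\eps_0$,
\[
\phi\Big(\sum_it_iU_i^p\Big)\leq\frac1N\sum_i\int_\Omega U_i^{p+1}+Ck\,\eps|\ln\eps|-c\sum_i(t_i-1)^2-c\sum_{i<j}\lambda_{ij},
\]
where $U_i:=U_{x_i,\eps}$ and $\lambda_{ij}:=\big(1+|x_i-x_j|/\eps\big)^{2-N}$.
\end{prop}

\begin{proof}
For $a,b>0$, let
\[
\kappa(a,b):=\frac{(a+b)^q-a^q-b^q}q=\int_0^a\big((b+s)^{q-1}-s^{q-1}\big)\,ds.
\]
Since $1<q<2$, the integrand decreases strictly from the value $b^{q-1}$. Hence $\kappa$ is subadditive in $a$ and, by symmetry,
\begin{equation}\label{kappa}
\kappa(a,b)<\min\{ab^{q-1},a^{q-1}b\}\leq(ab)^{q/2}.
\end{equation}
Let $f_i:=t_iU_i^p$. Subadditivity and induction on $k$ give
\[
\phi\Big(\sum_if_i\Big)\leq\sum_i\phi(f_i)+\sum_{i<j}E_{ij},\qquad E_{ij}:=\int_\Omega\kappa(f_i,f_j)-\int_\Omega f_iKf_j.
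\]
By Lemma \ref{l:bubble}, $\int_\Omega U_i^pKU_i^p\geq2\int_\Omega U_i^{p+1}-\|U_i\|^2\geq\int_\Omega U_i^{p+1}-C\eps|\ln\eps|$. Therefore
\[
\phi(f_i)\leq\Big(\frac{t_i^q}q-\frac{t_i^2}2\Big)\int_\Omega U_i^{p+1}+C\eps|\ln\eps|\leq\frac1N\int_\Omega U_i^{p+1}-c(t_i-1)^2+C\eps|\ln\eps|.
\]

It remains to prove that $E_{ij}\leq-c\lambda_{ij}$ if $\tau$ and $\eps_0$ are small. This statement involves only two bubbles, and it suffices to show that $\limsup E_{12}/\lambda_{12}<0$ along any sequence with $\eps\to0$ and $t_1,t_2\to1$. Let $R:=|x_1-x_2|/\eps$.

If $R\to\infty$, then \eqref{G}, applied on $B_\eps(x_1)\times B_\eps(x_2)$, gives $\int_\Omega f_1Kf_2\geq c\lambda_{12}$. On the other hand, by \eqref{kappa},
\[
\int_\Omega\kappa(f_1,f_2)\leq C\int_{\R^N}(U_1U_2)^{\frac N{N-2}}\leq CR^{-N}\ln R=o(\lambda_{12}).
\]
If $R$ is bounded, then $\int_\Omega f_1Kf_2\geq\int_\Omega U_1^pU_2-o(1)$ by Lemma \ref{l:bubble}. After rescaling around $x_1$, the domain converges to a set $\Omega_\infty$, which is $\R^N$ or a half-space, and $U_1,U_2$ converge to bubbles $\widetilde U_1,\widetilde U_2$. By the strict inequality in \eqref{kappa},
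\[
\limsup E_{12}\leq\int_{\Omega_\infty}\big(\kappa(\widetilde U_1^p,\widetilde U_2^p)-\widetilde U_1^p\widetilde U_2\big)<0.\qedhere
\]
\end{proof}

Let $\cC(\Sigma)$ be the manifold of unordered configurations $x=\{x_1,\dots,x_k\}$ of $k$ distinct points of $\Sigma$. From now on, $k$ is a power of $2$. In case (A), let $F:\Omega\to\R^{N-1}$ be the projection onto the first $N-1$ coordinates, and let
\[
Z:=\{x\in\cC(\Sigma):F(x_1)=\dots=F(x_k)\}.
\]
In case (B), let $Z:=\cC(\Sigma)$. We write $\cH^*$ for \v Cech cohomology with coefficients in $\Z_2$, and $\cH^*_c$ for its version with compact supports.

\begin{lemma}\label{l:BU}
There are a compact set $Q\subset\cC(\cB)$ and a class $\alpha\in\cH^*(\cC(\Sigma),\cC(\Sigma)\setminus Q)$ whose image $\alpha|_Z$ in $\cH^*_c(Z)$ is nonzero.
\end{lemma}

\begin{proof}
The set $\cC(\cB)$ is open and connected, so extension by zero $\cH_c^*(\cC(\cB))\to\cH_c^*(\cC(\Sigma))$ is injective in the top degree. This settles case (B).

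In case (A), consider the vector bundle over $\cC(\Sigma)$ whose fiber at $x$ consists of the maps $x\to\R^{N-1}$ with zero sum. Let $w$ be its top Stiefel--Whitney class, of degree $(N-1)(k-1)$. The section $x_i\mapsto F(x_i)-\frac1k\sum_jF(x_j)$ vanishes exactly on $Z$, so $w=0$ on $\cC(\Sigma)\setminus Z$.

It is known that $w\neq0$ on $\cC(\cB)\cong\cC(\R^N)$, see \cite{Gr,KHA,BLZ}; we recall the reason. Attach a unit vector to each inner vertex of the complete binary tree with $k$ leaves. Send each leaf to $\sum_j\pm4^{-j}v_j$, where $v_j$ is the vector at its ancestor of depth $j$ and the sign records the branch taken. The resulting configurations form a closed manifold of dimension $(N-1)(k-1)$. On it the section has exactly one zero, where all the vectors are vertical, and this zero is transversal.

By Poincar\'e duality, there is $\alpha\in\cH_c^*(\cC(\cB))$ such that $\alpha\cup w$ is the nonzero top class. We extend $\alpha$ by zero to $\cC(\Sigma)$, where $\alpha\cup w$ is still nonzero. If $\alpha|_Z=0$, then $\alpha$ comes from $\cH_c^*(\cC(\Sigma)\setminus Z)$, and hence $\alpha\cup w=0$, a contradiction.
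\end{proof}

Set $\eps_+:=k^{-1-1/N}$, and let $\eps_-\in(0,\eps_+)$ be a number to be fixed later. Let $T^\circ$ be the set of triples $(x,t,\eps)$ in which $x\in Z$, each point $x_i$ carries a label $t_i\in(1-\tau,1+\tau)$, and $\eps\in(\eps_-,\eps_+)$. Let $T$ be the closure of $T^\circ$ in $\big((\overline\Sigma\times\R)^k/\mathfrak S_k\big)\times\R$, where $\mathfrak S_k$ is the symmetric group. Then $T$ is compact and $\partial T:=T\setminus T^\circ$ is closed. Define
\[
\gamma(x,t,\eps):=\sum_it_iU_{x_i,\eps}^p\in X.
\]

\begin{lemma}\label{l:T}
If $k$ is large, then, for every choice of $\eps_-$,
\[
\max_T\phi\circ\gamma\leq k\beta+Ck^{-1/N}\ln k,\qquad\max_{\partial T}\phi\circ\gamma\leq k\beta+Ck\,\eps_-|\ln\eps_-|,
\]
with $C$ independent of $k$ and $\eps_-$.
\end{lemma}

\begin{proof}
By Proposition \ref{p:upper} and Lemma \ref{l:bubble}, $\phi\circ\gamma\leq k\beta+Ck\eps|\ln\eps|$ on $T$. This gives the first bound, and also the second one at points with $\eps=\eps_-$.

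At any other point of $\partial T$, one of the following occurs: $|t_i-1|=\tau$ for some $i$; two points coincide; in case (A), some $x_i$ lies on $\partial\Omega$; or $\eps=\eps_+$. In the first three situations, the bound in Proposition \ref{p:upper} is lowered by a positive constant independent of $k$. The same is true in the last one, because then
\begin{equation}\label{inter}
\sum_{i<j}\lambda_{ij}\geq ck(k\eps_+)^{N-2}=ck^{2/N}.
\end{equation}
Indeed, in case (A) the points lie on a segment of bounded length, so at least half of the gaps between consecutive points are at most $C/k$. In case (B), every $\lambda_{ij}$ is at least $c\eps_+$. Since $k\eps_+|\ln\eps_+|\to0$, in all four situations $\phi\circ\gamma<k\beta$ for large $k$.
\end{proof}

\subsection{A barrier above the level $k\beta$}

In this subsection $k$ is fixed, and constants may depend on it. Let $Q$ and $\alpha$ be given by Lemma \ref{l:BU}. Let $Q'\subset\cC(\cB)$ be a compact neighborhood of $Q$, and choose $r>0$ such that the points of each configuration in $Q'$ are at least $3r$ apart.

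Let $\cE$ be the set of measures $\sum_is_i\delta_{y_i}$ with $y\in\cC(\Sigma)$ and $s_i>0$. With the fiber coordinates $\ln s_i$, it is a vector bundle of rank $k$ over $\cC(\Sigma)$. We identify $y$ with the point $\sum_i\delta_{y_i}$ of the zero section. Let $\cE'\subset\cE$ be the compact set where $y\in Q'$ and $s_i\in[\frac12,2]$. We metrize weak convergence of nonnegative measures on $\overline\Omega$ by the bounded Lipschitz distance and, for $f\in X$, we put
\[
\rho_f:=m^{-1}f^q\,dx,\qquad V(f):=\dist(\rho_f,\cE').
\]
Since $\cC(\Sigma)$ is a manifold, the projection $\cE'\to\cC(\Sigma)$ extends continuously to a neighborhood of $\cE'$ in the space of measures. Let $y(f)$ be the value of this extension at $\rho_f$. For small $\theta_0>0$, we obtain a continuous map
\[
\Psi:\cO:=\{V<\theta_0\}\to\cE,\qquad\Psi(f):=\sum_i\rho_f\big(B_r(y_i(f))\big)\,\delta_{y_i(f)}.
\]
By the compactness of $\cE'$,
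\begin{equation}\label{close}
\dist(\Psi(f),\rho_f)\to0\qquad\text{uniformly as }V(f)\to0.
\end{equation}
For $\theta\in(0,\theta_0)$, consider the closed subset of $X$ given by
\[
P_\theta:=\{f\in X:V(f)=\theta,\ \Psi(f)\in Q\}.
\]

\begin{prop}\label{p:lower}
If $\theta$ is small, then $\inf_{P_\theta}\phi>k\beta$.
\end{prop}

\begin{proof}
Let $C_r$ be an upper bound for $G(x,x')$ when $|x-x'|\geq r$, and apply Lemma \ref{l:local} with $L=2k(C_r+1)$. We decrease $\sigma$ so that $\sigma<r$, so that moving each point of a configuration in $Q$ by at most $\sigma$ within $\Sigma$ gives a configuration in $Q'$, and, in case (A), so that $\sigma<\dist(\cB,\partial\Omega)$.

Let $f\in P_\theta$ and $y=y(f)$. Then $y\in Q$ and $\int_{B_r(y_i)\cap\Omega}f^q=m$ for every $i$. For $s\in[\frac\sigma2,\sigma]$, write
\[
f=\sum_if_i+g,\qquad f_i:=f\chi_{B_s(y_i)},\qquad a(s):=\sum_i\|f_i\|_1,\qquad b(s):=\|g\|_q^q.
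\]
By \eqref{close} and H\"older's inequality, $a(\sigma)$ and $b(\sigma/2)$ tend to zero uniformly as $\theta\to0$. We have
\begin{equation}\label{split}
\phi(f)=\sum_i\phi(f_i)-\sum_{i<j}\int_\Omega f_iKf_j+\phi(g)-\int_\Omega gK(f-g).
\end{equation}
The function $t\mapsto\frac tq-\frac D2t^{2/q}$ attains its maximum $\beta$ at $t=m$, and $m-b(s)\leq\|f_i\|_q^q\leq m$. Hence, by \eqref{local},
\begin{equation}\label{each}
\phi(f_i)\geq\beta-Cb(s)^2+\tfrac L2\|f_i\|_1^2.
\end{equation}
The second sum in \eqref{split} is at most $C_ra(s)^2$, and $\phi(g)\geq\frac1qb(s)-Cb(s)^{2/q}$. For the last term, let $\frac\sigma2\leq s'<s$ and split $f-g$ at distance $s'$ from $y$. The continuity of $K:L^q\to L^{p+1}$ and \eqref{G} give
\[
\int_\Omega gK(f-g)\leq Cb(s)^{\frac1q}\Big(b(s')^{\frac1q}+(s-s')^{2-N}a(s)\Big).
\]
By Young's inequality we conclude that, for small $\theta$,
\[
\phi(f)-k\beta\geq a(s)^2+\tfrac14b(s)-Cb(s')^p-C(s-s')^{-2N}a(\sigma)^{p+1}.
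\]
We use this with $s=s_j:=\frac\sigma2(1+2^{-j})$ and $s'=s_{j+1}$, multiply by $8^{-Nj}$, and sum over $j\geq0$. If $\theta$ is small, then each term $b(s_{j+1})^p$ is absorbed by the term $\frac14b(s_{j+1})$ of the next inequality, and the sum of the terms $a(\sigma)^{p+1}$ is absorbed by $\frac12a(\sigma)^2$. Thus
\[
\phi(f)-k\beta\geq c\big(a(\sigma)^2+b(\sigma)\big)\qquad\text{for all }f\in P_\theta.
\]

Fix such a $\theta$, and suppose that $\phi(f)\to k\beta$ along a sequence in $P_\theta$. Then $a(\sigma)\to0$ and $b(\sigma)\to0$. Taking $s=\sigma$ in \eqref{split} and \eqref{each}, we get $\|f_i\|_q^q\to m$ and $\phi(f_i)\to\beta$, so that $\int_\Omega f_iKf_i\to m$. By Lemma \ref{l:conc}, $\rho_f\rightharpoonup\sum_i\delta_{z_i}$ with $z_i\in\Sigma$, and $z\in Q'$ by the choice of $\sigma$. Hence $V(f)\to0$, which is impossible because $V(f)=\theta$.
\end{proof}

Next we show that $\gamma$ links with the barrier.

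\begin{lemma}\label{l:link}
If $\theta$ is small and $\eps_-$ is small depending on $\theta$, then $\gamma:(T,\partial T)\to(X,X\setminus P_\theta)$ is a map of pairs which is nonzero in cohomology.
\end{lemma}

\begin{proof}
Let $\widehat\alpha\in\cH^*(\cE,\cE\setminus Q)$ be the product of $\alpha$ with the Thom class of $\cE$, and let $e$ generate $\cH^1(\R,\R\setminus\{\theta\})$. By excision, we may define
\[
\Lambda:=(\Psi,V)^*(\widehat\alpha\times e)\in\cH^*(\cO,\cO\setminus P_\theta)\cong\cH^*(X,X\setminus P_\theta).
\]
The Thom isomorphism gives $\cH^*(T,\partial T)=\cH_c^*(T^\circ)\cong\cH_c^{*-k-1}(Z)$. We show that $\gamma^*\Lambda$ corresponds to $\alpha|_Z$, which is nonzero by Lemma \ref{l:BU}.

As $\eps\to0$, we have $\rho_{\gamma(x,t,\eps)}\to\sum_it_i^q\delta_{x_i}\in\cE'$ uniformly for $x\in Q'$ and $|t_i-1|\leq\tau$. For these $x$ and $t$, the maps $\Psi\circ\gamma$ and $V\circ\gamma$ therefore extend continuously to $\eps=0$, with values $\sum_it_i^q\delta_{x_i}$ and $0$. Fix $\eps_1\in(0,\eps_+)$ such that, for $x\in Q'$ and $\eps\leq\eps_1$, we have $\gamma\in\cO$ and
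\begin{equation}\label{side}
\Psi(\gamma(x,t,\eps))\notin Q\qquad\text{if }x\in\partial Q'\text{ or }|t_i-1|=\tau\text{ for some }i.
\end{equation}

For small $\theta$, compactness gives $V\circ\gamma>\theta$ whenever $\eps_1\leq\eps\leq\eps_+$. Moreover, for small $\theta$ and all $\eps\in(0,\eps_+]$, the condition $\gamma(x,t,\eps)\in P_\theta$ forces $x$ to lie in the interior of $Q'$. Indeed, along a sequence of such points with $\theta\to0$, \eqref{close} gives $\rho_\gamma\rightharpoonup\sum_i\delta_{y_i}$ with $y\in Q$. Then $\eps\to0$, the limit measure is supported on the limits of the points $x_i$, and so $x\to y$.

Having fixed $\theta$, we take $\eps_-<\eps_1$ so small that $V\circ\gamma<\theta$ when $x\in Q'$ and $\eps=\eps_-$. Let
\[
T_1:=\{(x,t,\eps)\in T:x\in Q',\ \eps\leq\eps_1\},\qquad T_1^\circ:=\{(x,t,\eps)\in T^\circ:x\in\operatorname{int}Q',\ \eps<\eps_1\}.
\]
Then $\gamma^{-1}(P_\theta)\subset T_1^\circ$. Thus $\gamma$ is a map of pairs, and $\gamma^*\Lambda$ can be computed on $(T_1,T_1\setminus T_1^\circ)$. Consider on $T_1$ the homotopy
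\[
\Big(\Psi(\gamma(x,t,s\eps)),\ \ sV(\gamma(x,t,\eps))+(1-s)\big(\theta+\eps-\tfrac{\eps_-+\eps_1}2\big)\Big),\qquad s\in[0,1].
\]
By \eqref{side} and the inequalities for $V$, it keeps $T_1\setminus T_1^\circ$ away from $Q\times\{\theta\}$. At $s=0$ it is the product of the embedding $(x,t)\mapsto\sum_it_i^q\delta_{x_i}$ with a translation in $\eps$. This map pulls $\widehat\alpha\times e$ back to the image of $\alpha|_Z$ under the Thom isomorphism.
\end{proof}

\subsection{Proof of the multiplicity result}

\begin{proof}[Proof of Theorem \ref{th:mult}]
Let $k$ be a large power of $2$, and let $b:=k\beta+Ck^{-1/N}\ln k$ be the bound in Lemma \ref{l:T}. Fix $\theta$ so that Proposition \ref{p:lower} and Lemma \ref{l:link} apply. Choose $a\in(k\beta,b)$ with $a<\inf_{P_\theta}\phi$. Then take $\eps_-$ so small that Lemma \ref{l:link} holds and $\phi\circ\gamma\leq a$ on $\partial T$.

If $[a,b]$ contained no Palais--Smale level, then Lemma \ref{l:def} would give a homotopy $\eta_s\circ\gamma$ of maps $(T,\partial T)\to(X,X\setminus P_\theta)$ ending at a map with values in $X\setminus P_\theta$. This contradicts Lemma \ref{l:link}. Since $k\beta\in\beta_0\Z$, Lemma \ref{l:PS} yields a critical point $u_k$ of $I$ and an integer $j_k$ such that
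\begin{equation}\label{levels}
0<I(u_k)-j_k\beta_0\leq Ck^{-1/N}\ln k.
\end{equation}
For large $k$ the right-hand side is less than $\beta_0$. Then $u_k\neq0$, so $u_k$ solves \eqref{P}, and $j_k\geq0$ because $I(u_k)>0$.

Suppose that a subsequence of $(u_k)$ is bounded in $L^\infty(\Omega)$. Since $\|u_k\|\geq c$ by the Sobolev inequality, we may assume that it converges in $C^2(\overline\Omega)$ to a solution $u$ of \eqref{P}. As $u>0$ in $\overline\Omega$, the map $v\mapsto v-Kv^p$ is analytic and Fredholm near $u$ in $C(\overline\Omega)$. A Lyapunov--Schmidt reduction identifies the nearby solutions with critical points of a real analytic function of finitely many variables, whose values there are their energies. By the \L ojasiewicz inequality (see \cite{Si}), $I(u_k)=I(u)$ for large $k$. This contradicts \eqref{levels}.
\end{proof}

\begin{remark}
The proof does not describe the shape of the solutions, and we do not claim that their energies are unbounded for fixed $\mu$. If $N\geq7$ and $H>0$, then \cite{DRW} implies that the energy of any nonconstant solution tends to infinity as $\mu\to0$.
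\end{remark}

\section{Uniqueness in dimension three}\label{s:3d}

In this section $N=3$ and $H\geq0$, and constants do not depend on $\mu$.

\begin{prop}\label{p:bound}
Let $u_n$ solve \eqref{P} with $\mu=\mu_n\to0$. Then $(u_n)$ is bounded in $L^\infty(\Omega)$.
\end{prop}

\begin{proof}
We drop the index $n$ and assume by contradiction that $a:=1/\|u\|_\infty\to0$. Let $\eps:=a^2$. We extend $u$ to a neighborhood of $\overline\Omega$ by reflection along the normals. The extension solves $-\Delta_gu+\mu u=u^5$ for a Lipschitz metric $g$ which is Euclidean in $\overline\Omega$.

Place the origin at a maximum point of $u$ in $\overline\Omega$, and let $d$ be its distance to $\partial\Omega$. By elliptic estimates and \cite{CGS},
\begin{equation}\label{blow}
a\,u(\eps y)\to(1+|y|^2/3)^{-1/2}\qquad\text{in }C^1_{loc}(\R^3).
\end{equation}
If $d/\eps\to\infty$, we speak of the \emph{interior case} and set $r_0:=d$. Otherwise we may assume that $d/\eps$ is bounded. The limit in \eqref{blow} is then even with respect to the limiting boundary plane, so $d/\eps\to0$. In this \emph{boundary case} we move the origin to the closest point of $\partial\Omega$, which does not affect \eqref{blow}, and we let $r_0$ be a small constant.

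\smallskip

\noindent 1) Let $r$ be the largest number in $(0,r_0]$ such that $|x|u(x)\leq2a$ in $B_r$. Since $\sqrt3<2$, \eqref{blow} gives $r/\eps\to\infty$. It also gives $\int_\Omega u^5\geq ca$, so $u\geq ca/\mu$ by \eqref{G}. Hence $r\leq C\mu\to0$. By the definition of $r$ and Schauder estimates,
\begin{equation}\label{decay}
u\leq\frac{Ca}{\eps+|x|}\ \text{ in }B_r,\qquad|\nabla^ju|\leq\frac{Ca}{(\eps+|x|)^{1+j}}\ \text{ in }\overline\Omega\cap B_{3r/4},\quad j=1,2.
\end{equation}

Let $\widehat u(y):=\frac ra\,u(ry)$ and $\widehat f(y):=\frac{r^3}a\,u(ry)^5$. Then $-\Delta_{\widehat g}\widehat u+\mu r^2\widehat u=\widehat f$, where $\widehat g$ converges to the Euclidean metric in $W^{1,\infty}_{loc}$. By the weak Harnack inequality \cite[Theorem 8.18]{GT}, $\widehat u$ converges weakly in $L^2_{loc}(\R^3)$ to a nonnegative superharmonic function $w$, and $\widehat f\rightharpoonup-\Delta w$ as measures. By \eqref{blow} and \eqref{decay}, $\widehat f\rightharpoonup4\pi\sqrt3\,\delta_0$ in $B_1$, and $\widehat u\to w$ in $C^1_{loc}(B_1\setminus\{0\})$. The Riesz decomposition gives
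\[
w=\sqrt3\,|y|^{-1}+W,
\]
where $W\geq0$ is superharmonic in $\R^3$ and harmonic in $B_1$.

We claim that $W(0)>0$. If not, then $W\equiv0$, and hence $\widehat f\to0$ in $L^1_{loc}(\R^3\setminus\{0\})$. If $r=r_0$, then we are in the interior case and $d=r\to0$. The mirror image of $B_\eps$ then gives $\widehat f$ a mass of at least $c$ near $|y|=2$, which is impossible. Therefore $r<r_0$, and $\widehat u(y)=2$ at some point with $|y|=1$. Since $u\leq1/a$,
\[
\int_{B_{r/2}(ry)}u^6\leq\int_{B_{1/2}(y)}\widehat f\to0.
\]
By the standard $\eps$-regularity estimate, $r^2u^4$ is bounded in $B_{r/4}(ry)$. Thus $\widehat u$ solves a linear equation with bounded potential in $B_{1/4}(y)$, and it converges uniformly near the limit of the points $y$. At that limit point $w=2\neq\sqrt3$, a contradiction.

\smallskip

\noindent 2) Fix a small $\theta\in(0,\frac18)$ and let $\varrho:=\theta r$. With $e:=\frac12|\nabla u|^2+\frac\mu2u^2-\frac16u^6$, the Pohozaev identity in $\Omega\cap B_\varrho$ reads
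\begin{equation}\label{poho}
\int_{\Omega\cap\partial B_\varrho}\Big(\big(x\cdot\nabla u+\tfrac12u\big)\frac{x\cdot\nabla u}{\varrho}-\varrho\,e\Big)=\int_{\partial\Omega\cap B_\varrho}(x\cdot\nu)\,e-\mu\int_{\Omega\cap B_\varrho}u^2.
\end{equation}
By step 1, the left-hand side multiplied by $r/a^2$ converges to $-\frac{\sqrt3}2\,\omega\,W(0)+O(\theta)$, where $\omega=4\pi$ in the interior case and $\omega=2\pi$ in the boundary case. This limit is negative if $\theta$ is small. Since $r\to0$, we reach a contradiction once we prove that the right-hand side of \eqref{poho} is at least $-Ca^2$.

By \eqref{decay}, the last term in \eqref{poho} is $O(a^2)$, and this settles the interior case. In the boundary case, $|x\cdot\nu|\leq C|x|^2$ on $\partial\Omega$. Hence the terms $u^2$ and $u^6$ in $e$, as well as the region $|x|\leq\eps$, contribute $O(a^2)$. It remains to show that
\begin{equation}\label{goal}
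\int_{\partial\Omega\cap(B_\varrho\setminus B_\eps)}(x\cdot\nu)|\nabla u|^2\geq-Ca^2.
\end{equation}

\smallskip

\noindent 3) Let $x\in\partial\Omega$ with $\frac\eps2\leq|x|\leq\frac r4$, and let $\Gamma(x):=\frac1{4\pi|x|}$. Green's formula in $\Omega\cap B_{r/2}$ and \eqref{decay} give
\[
\tfrac12u(x)=\int_{\Omega\cap B_{r/2}}\Gamma(x-y)(u^5-\mu u)\,dy-\int_{\partial\Omega\cap B_{r/2}}u\,\partial_{\nu(y)}\Gamma(x-y)+O(a/r).
\]
Let $A:=\frac1{2\pi}\int_{\Omega\cap B_{r/2}}u^5=O(a)$. Splitting the first integral at $|y|=|x|/2$ and using \eqref{decay}, we find that it equals $\frac A{2|x|}+O(a\eps|x|^{-2}+ar)$. For $x,y\in\partial\Omega$ we have $|\partial_{\nu(y)}\Gamma(x-y)|\leq C/|x-y|$, so the second integral is $O(a\ln(r/|x|))$. Therefore
\[
\Big|u(x)-\frac A{|x|}\Big|\leq\frac{Ca}{|x|}\,\xi(|x|),\qquad\xi(s):=\frac\eps s+\Big(\frac sr\Big)^{1/2}.
\]
We interpolate on $\partial\Omega$ between this estimate and the bound for $\nabla^2u$ in \eqref{decay}. Since $\nabla u$ is tangent to $\partial\Omega$, we obtain
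\[
|\nabla u(x)|^2=\frac{A^2}{|x|^4}+O\Big(\frac{a^2}{|x|^4}\,\xi(|x|)^{1/2}\Big)\qquad\text{on }\partial\Omega\cap(B_\varrho\setminus B_\eps).
\]
By \eqref{II}, the integral in \eqref{goal} is equal to
\[
\pi A^2H(0)\ln\frac\varrho\eps+O(a^2)+O\Big(a^2\int_\eps^r\xi(s)^{1/2}\,\frac{ds}s\Big)=\pi A^2H(0)\ln\frac\varrho\eps+O(a^2).
\]
As $H(0)\geq0$, \eqref{goal} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:3d}]
Suppose that there are nonconstant solutions $u_n$ with $\mu_n\to0$. By Proposition \ref{p:bound}, $\int_\Omega u_n^5=\mu_n\int_\Omega u_n\to0$, and elliptic estimates give $\|u_n\|_\infty\to0$. Let $\overline u_n$ be the average of $u_n$. Testing the equation with $u_n-\overline u_n$, as in \cite{LNT}, we get
\[
\int_\Omega|\nabla u_n|^2\leq\int_\Omega(u_n^5-\overline u_n^5)(u_n-\overline u_n)\leq5\|u_n\|_\infty^4\|u_n-\overline u_n\|_2^2.
\]
For large $n$ this contradicts the Poincar\'e--Wirtinger inequality.
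\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Clearly 1 implies 2. Theorem \ref{th:mult} shows that 2 implies 3, and Theorem \ref{th:3d} shows that 3 implies 1.
\end{proof}

\section{Closed manifolds}\label{s:man}

\begin{proof}[Proof of Theorem \ref{th:man}]
We run the argument of Section \ref{s:mult} with $K=(-\Delta_g+h)^{-1}$, $\|u\|^2=\int_M(|\nabla u|^2+hu^2)$, $\Sigma=M$, and $m=S^{N/2}$. For $\cB$ we take a small geodesic ball on whose closure $h>\frac{N-2}{4(N-1)}S_g$. The two-sided bound in \eqref{G} and Lemma \ref{l:PS} hold on $M$, see \cite{DHR}. So does Lemma \ref{l:conc}, with $D_z=1/S$ for every $z$. The geometry of $\Omega$ was used in three further places, which we now check.

\smallskip

\noindent 1) \emph{The upper estimate.} Let $\widetilde U$ be the bubble with $|y-x|$ replaced by the geodesic distance $d_g(x,y)$. Let $U=U_{x,\eps}:=\chi(d_g(x,\cdot))\,\widetilde U$, where $\chi$ is a fixed cutoff, equal to $1$ near $0$ and supported below the injectivity radius. In normal coordinates one finds
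\begin{equation}\label{man}
|-\Delta_gU+hU-U^p|\leq C\widetilde U,\qquad\int_MU^{p+1}=S^{N/2}+O(\eps^2).
\end{equation}
This implies Lemma \ref{l:bubble} i), and then the proof of Proposition \ref{p:upper} applies.

\smallskip

\noindent 2) \emph{The local inequality.} Let $\omega_\eps:=\eps^2|\ln\eps|$ if $N=4$ and $\omega_\eps:=\eps^2$ if $N\geq5$. For $x$ near $\overline\cB$, the first estimate in \eqref{three} is Aubin's expansion \cite{Au}, whose leading coefficient is a positive multiple of $h(x)-\frac{N-2}{4(N-1)}S_g(x)$. By \eqref{man},
\[
\|I'(U)\|^2\leq C\|\widetilde U\|_q^2=o(\omega_\eps),\qquad\langle U,\zeta\rangle^2\leq C\eps^{N-2}=o(\omega_\eps)\quad\text{for }0\leq\zeta\leq1.
\]
Thus \eqref{three} holds. Lemma \ref{l:local} follows from the argument for case (B), now without reflection and with $v$ orthogonal to all the derivatives of $U$ with respect to its parameters.

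\smallskip

\noindent 3) \emph{The set $Z$.} Take a smooth triangulation of $M$. A generic choice of values at the vertices gives a continuous map $F:M\to\R^{N-1}$ which is affine of rank $N-1$ on each $N$-simplex. We define $Z$ with this map. The class $w$ does not depend on $F$, so Lemma \ref{l:BU} holds. Each fiber of $F$ is covered by a bounded number of arcs of bounded length, and one of them contains at least $ck$ of the points $x_i$. Hence \eqref{inter} holds as well.

\smallskip

With these facts, Lemma \ref{l:T}, Proposition \ref{p:lower}, and Lemma \ref{l:link} hold with the same proofs. As in the proof of Theorem \ref{th:mult}, we obtain positive solutions which satisfy \eqref{levels} and are unbounded in $L^\infty(M)$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{APY} Adimurthi, F. Pacella, S. L. Yadava, Interaction between the geometry of the boundary and positive solutions of a semilinear Neumann problem with critical nonlinearity, \emph{J. Funct. Anal.} 113 (1993).

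\bibitem{AY} Adimurthi, S. L. Yadava, Existence and nonexistence of positive radial solutions of Neumann problems with critical Sobolev exponents, \emph{Arch. Ration. Mech. Anal.} 115 (1991); Nonexistence of positive radial solutions of a quasilinear Neumann problem with a critical Sobolev exponent, ibid. 139 (1997).

\bibitem{Au} T. Aubin, \'Equations diff\'erentielles non lin\'eaires et probl\`eme de Yamabe concernant la courbure scalaire, \emph{J. Math. Pures Appl.} 55 (1976).

\bibitem{BC} A. Bahri, J.-M. Coron, On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain, \emph{Comm. Pure Appl. Math.} 41 (1988).

\bibitem{BBK} Y. Baryshnikov, P. Bubenik, M. Kahle, Min-type Morse theory for configuration spaces of hard spheres, \emph{Int. Math. Res. Not.} (2014).

\bibitem{BE} G. Bianchi, H. Egnell, A note on the Sobolev inequality, \emph{J. Funct. Anal.} 100 (1991).

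\bibitem{BLZ} P. Blagojevi\'c, W. L\"uck, G. Ziegler, Equivariant topology of configuration spaces, \emph{J. Topol.} 8 (2015).

\bibitem{BKP} C. Budd, M. C. Knaap, L. A. Peletier, Asymptotic behaviour of solutions of elliptic equations with critical exponents and Neumann boundary conditions, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 117 (1991).

\bibitem{CGS} L. Caffarelli, B. Gidas, J. Spruck, Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth, \emph{Comm. Pure Appl. Math.} 42 (1989).

\bibitem{CWY} W. Chen, J. Wei, S. Yan, Infinitely many solutions for the Schr\"odinger equations in $\R^N$ with critical growth, \emph{J. Differential Equations} 252 (2012).

\bibitem{Ch} P. Cherrier, Meilleures constantes dans des in\'egalit\'es relatives aux espaces de Sobolev, \emph{Bull. Sci. Math.} 108 (1984).

\bibitem{CK} M. Comte, M. C. Knaap, Existence of solutions of elliptic equations involving critical Sobolev exponents with Neumann boundary condition in general domains, \emph{Differential Integral Equations} 4 (1991).

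\bibitem{Dr} O. Druet, Compactness for Yamabe metrics in low dimensions, \emph{Int. Math. Res. Not.} (2004).

\bibitem{DHR} O. Druet, E. Hebey, F. Robert, \emph{Blow-up Theory for Elliptic PDEs in Riemannian Geometry}, Princeton University Press, 2004.

\bibitem{DRW} O. Druet, F. Robert, J. Wei, The Lin--Ni's problem for mean convex domains, \emph{Mem. Amer. Math. Soc.} 218 (2012).

\bibitem{GT} D. Gilbarg, N. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{Gr} M. Gromov, Isoperimetry of waists and concentration of maps, \emph{Geom. Funct. Anal.} 13 (2003).

\bibitem{GP} M. Grossi, F. Pacella, Positive solutions of nonlinear elliptic equations with critical Sobolev exponent and mixed boundary conditions, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 116 (1990).

\bibitem{GS} P. Gyrya, L. Saloff-Coste, Neumann and Dirichlet heat kernels in inner uniform domains, \emph{Ast\'erisque} 336 (2011).

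\bibitem{KHA} R. Karasev, A. Hubard, B. Aronov, Convex equipartitions: the spicy chicken theorem, \emph{Geom. Dedicata} 170 (2014).

\bibitem{LZ} Y. Y. Li, M. Zhu, Yamabe type equations on three dimensional Riemannian manifolds, \emph{Commun. Contemp. Math.} 1 (1999).

\bibitem{LN} C.-S. Lin, W.-M. Ni, On the diffusion coefficient of a semilinear Neumann problem, in \emph{Lecture Notes in Math.} 1340, Springer, 1988.

\bibitem{LNT} C.-S. Lin, W.-M. Ni, I. Takagi, Large amplitude stationary solutions to a chemotaxis system, \emph{J. Differential Equations} 72 (1988).

\bibitem{Li} P.-L. Lions, The concentration-compactness principle in the calculus of variations. The limit case, I and II, \emph{Rev. Mat. Iberoamericana} 1 (1985).

\bibitem{PT} D. Pierotti, S. Terracini, On a Neumann problem with critical exponent and critical nonlinearity on the boundary, \emph{Comm. Partial Differential Equations} 20 (1995).

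\bibitem{RW} O. Rey, J. Wei, Arbitrary number of positive solutions for an elliptic problem with critical nonlinearity, \emph{J. Eur. Math. Soc.} 7 (2005).

\bibitem{ST} A. Salda\~na, H. Tavares, On the least-energy solutions of the pure Neumann Lane--Emden equation, arXiv:2101.07707.

\bibitem{Si} L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, \emph{Ann. of Math.} 118 (1983).

\bibitem{St} M. Struwe, A global compactness result for elliptic boundary value problems involving limiting nonlinearities, \emph{Math. Z.} 187 (1984).

\bibitem{VW} J. V\'etois, S. Wang, Infinitely many solutions for cubic nonlinear Schr\"odinger equations in dimension four, \emph{Adv. Nonlinear Anal.} 8 (2019).

\bibitem{WWY1} L. Wang, J. Wei, S. Yan, A Neumann problem with critical exponent in nonconvex domains and Lin--Ni's conjecture, \emph{Trans. Amer. Math. Soc.} 362 (2010).

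\bibitem{WWY2} L. Wang, J. Wei, S. Yan, On Lin--Ni's conjecture in convex domains, \emph{Proc. Lond. Math. Soc.} 102 (2011).

\bibitem{WXY} J. Wei, B. Xu, W. Yang, On Lin--Ni's conjecture in dimensions four and six, arXiv preprint, 2015.

\bibitem{WX} J. Wei, X. Xu, Uniqueness and a priori estimates for some nonlinear elliptic Neumann equations in $\R^3$, \emph{Pacific J. Math.} 221 (2005).

\bibitem{WY} J. Wei, S. Yan, Infinitely many solutions for the prescribed scalar curvature problem on $\mathbb S^N$, \emph{J. Funct. Anal.} 258 (2010).

\bibitem{Wu} F. Wu, Sign-changing solutions for the critical Neumann problem in the three-dimensional unit ball, arXiv:2610.02857.

\bibitem{Zh} M. Zhu, Uniqueness results through a priori estimates, I. A three dimensional Neumann problem, \emph{J. Differential Equations} 154 (1999).

\end{thebibliography}

\end{document}
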